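\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\Sp}{\mathbf S}
\newcommand{\Ha}{\mathcal H}
\newcommand{\XX}{\mathbf X}
\newcommand{\ee}{\mathbf e}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Nonlocal minimal surfaces in codimension two]{The classical limit of nonlocal minimal surfaces in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the singular sets of stationary $s$-harmonic maps into the circle with energy $O(1/(1-s))$ subconverge, as $s\nearrow1$, to a stationary rectifiable varifold of codimension two. In dimension three the varifold is integral whenever the Morse index stays bounded. Both results rest on a regularity theorem whose threshold is, asymptotically, the energy of one vortex.
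\end{abstract}

\maketitle

\section{Introduction}

The regularity theory of fractional harmonic maps began with Da Lio and Rivi\`ere \cite{DR}. For sphere-valued maps of any fixed order $s$, partial regularity is due to Millot, Pegon and Schikorra \cite{MPS}, and recent developments include \cite{KNS,HXZ,DHSW}. When $s>\frac12$ the singular set of a stationary map has codimension at least two. Maps into the circle attain this bound: a vortex has finite energy, of order $1/(1-s)$ per unit area of its axis. This led Serra \cite{Serra} to propose the singular sets of such maps as \emph{nonlocal minimal surfaces of codimension two}. Caselli, Freguglia and Picenni \cite{CFP} proved that the associated fractional mass $\Gamma$-converges to the area as $s\nearrow1$; see also \cite{Badran} for maps with prescribed singular set.

\medskip

The $\Gamma$-convergence says nothing about non-minimising critical points, which are the ones produced by min-max. Badran and Cozzi \cite{BC} obtained a small energy regularity theorem for critical points that is uniform as $s\nearrow1$. Its threshold is bounded, however, while a surface of unit area carries energy of order $1/(1-s)$. To our knowledge it has remained open whether nonlocal minimal surfaces of codimension two converge to minimal surfaces.

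\medskip

We answer this question in Euclidean domains. Theorem~\ref{t1} raises the threshold of \cite{BC}, for maps into the circle, to the energy of one vortex. Theorem~\ref{t2} deduces convergence to a stationary rectifiable varifold in every dimension. These are the counterparts of results of Lin--Rivi\`ere \cite{LR} and Bethuel--Brezis--Orlandi \cite{BBO} for the Ginzburg--Landau equation, and of Stern \cite{Stern} for $p$-harmonic maps.

Theorem~\ref{t3} shows that in dimension three a bound on the Morse index makes the limit \emph{integral}. We know of no such result for those two local models. For the Ginzburg--Landau equation, Pigati and Stern \cite{PS2} showed that integrality can fail already in dimension three, because of tightly wound helical vortices. In the self-dual abelian Higgs model, by contrast, it always holds \cite{PS1}.

\medskip

The proof of Theorem~\ref{t1} follows the scheme of \cite{BC}. Smooth solutions are first estimated by Schoen's argument \cite{Schoen}. Singular points are then treated by dimension reduction and a maximum principle on the link of a tangent map. At our energy level Schoen's rescaling produces a plane wave, which the Bochner and Harnack inequalities of \cite{BC} do not exclude. We exclude it with a div-curl estimate for the current, in the spirit of \cite{BBO,Stern}.

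For Theorem~\ref{t3} we reduce to a thin bundle of vortices around a line, by slicing and excess arguments modelled on \cite{Allard,HT,PS1}. The new point is that a bundle whose density is not the square of its degree is unstable. The destabilising variation reparametrises the line and dilates each cross-section by the same factor. For second inner variations in phase transitions, see \cite{Le}.

\subsection{Main results}

Let $n\ge2$, $s\in[\frac34,1)$ and $\alpha\coloneqq2-2s$. We identify $\R^2$ with $\mathbf C$ and write $v\wedge w=v^1w^2-v^2w^1$. For a bounded open set $\Omega\subset\R^n$ and $u\colon\R^n\to\Sp^1$, let
\[
\mathcal E_s(u,\Omega)\coloneqq\frac{c_{n,s}}4\iint_{\R^{2n}\setminus(\Omega^c)^2}\frac{|u(x)-u(y)|^2}{|x-y|^{n+2s}}\,dx\,dy,
\]
where $c_{n,s}\asymp\alpha$ is the constant in the definition of $(-\Delta)^s$. A map of finite energy is \emph{stationary $s$-harmonic} in $\Omega$ if it is critical for the variations
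\[
\exp(it\zeta)\,u\quad\text{and}\quad u\circ(\mathrm{id}+t\xi)^{-1},\qquad \zeta\in C_c^\infty(\Omega),\ \xi\in C_c^\infty(\Omega,\R^n).
\]
Its \emph{index} is the largest dimension of a space of fields $\xi$ on which the second derivative of the energy in $t$ is negative definite. Its singular set $\Sigma=\Sigma(u)$ is the set of points of $\Omega$ near which $u$ is not smooth.

Let $U$ be the Caffarelli--Silvestre extension of $u$ to the points $X=(x,z)\in\R^n\times(0,\infty)$. Set
\[
d\lambda\coloneqq\alpha z^{\alpha-1}dz,\qquad d\sigma\coloneqq dx\,d\lambda,\qquad e\coloneqq\tfrac12|\nabla U|^2,\qquad \mu\coloneqq\frac\alpha\pi\,e\,\sigma .
\]
Writing $B_r^+(x)$ for the half-ball centred at $(x,0)$ and $\omega_k$ for the volume of the unit ball of $\R^k$, define
\[
\Theta(x,r)\coloneqq\frac{\mu(B_r^+(x))}{\omega_{n-2}\,r^{n-2+\alpha}} .
\]
This quantity is invariant under rescaling of $u$.

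\begin{theorem}\label{t1}
For all $\Lambda\ge1$ and $\eta\in(0,1)$ there are $s_0\in(\frac34,1)$ and $C$, depending only on $n,\Lambda,\eta$, with the following property. If $s\in(s_0,1)$ and $u$ is stationary $s$-harmonic in $B_2$ with $\Theta(0,2)\le\Lambda$, then
\begin{equation}\label{grad}
|\nabla U(X)|\le C\Big(\frac1{\dist(X,\Sigma)}+\frac1{\sqrt\alpha}\Big)\qquad\text{in }B_1\times(0,\infty),
\end{equation}
and
\begin{equation}\label{lower}
\Theta(x,r)\ge1-\eta\qquad\text{whenever }x\in\Sigma\text{ and }B_r(x)\subset B_2 .
\end{equation}
\end{theorem}

\begin{remark}
In particular, if $\Theta(0,2)\le1-2\eta$ then $u$ is smooth in a ball $B_{\delta}$ with $\delta=\delta(n,\eta)$. The hypothesis of \cite[Theorem 2]{BC} forces $\Theta=O(1-s)$.

The threshold $1$ is optimal. The vortex $x'/|x'|$, $x'=(x_1,x_2)$, has $\Theta(0,r)\to1$ as $s\nearrow1$. It is stationary $s$-harmonic, because both first variations are distributions supported on the axis, invariant along it, and homogeneous of non-integer degree. Plane waves show that the term $\alpha^{-1/2}$ is needed.
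\end{remark}

\begin{theorem}\label{t2}
Let $s_j\nearrow1$ and let $u_j$ be stationary $s_j$-harmonic in $\Omega$. Suppose that $(1-s_j)\mathcal E_{s_j}(u_j,\Omega)$ is bounded or, more generally, that the measures $\mu_j$ are locally bounded in $\Omega\times[0,\infty)$. Then, along a subsequence,
\[
\mu_j\rightharpoonup\frac1{2\pi}|h|^2dx+\|V\| ,
\]
where
\begin{itemize}
\item[(i)] $h$ is a smooth closed and coclosed $1$-form in $\Omega$;
\item[(ii)] $V$ is a stationary rectifiable $(n-2)$-varifold in $\Omega$ with density at least $1$ on its support;
\item[(iii)] $\Sigma(u_j)\to\spt\|V\|$ locally in the Hausdorff sense, and $\sqrt{\alpha_j}\,u_j\wedge\nabla u_j\to h$ locally uniformly in $\Omega\setminus\spt\|V\|$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{t3}
In Theorem~\ref{t2}, suppose that $n=3$ and that the indices of the $u_j$ are bounded. Then $V$ is an integral varifold.
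\end{theorem}

\begin{remark}
By \cite{AA}, $V$ is then a locally finite net of segments with integer multiplicities, balanced at the vertices. We do not know whether Theorem~\ref{t3} holds for $n\ge4$. In view of \cite{PS2} we expect, but do not prove, that the index bound cannot be dropped.
\end{remark}

\subsection{The extension method}

The extension is the convolution of $u$ with the unit mass kernel $K_z(x)=p_{n,s}z^{2s}(|x|^2+z^2)^{-(n+2s)/2}$, see \cite{CS}. For $w\in H^s(\R^n)$ with extension $W$,
\[
\mathcal E_s(w,\R^n)=\frac{\delta_s}{2\alpha}\int|\nabla W|^2d\sigma,\qquad \delta_s=2^{2s-1}\frac{\Gamma(s)}{\Gamma(1-s)},\qquad\frac{\delta_s}\alpha\to1 ,
\]
and $W$ has the least energy among functions with trace $w$. By Lemma~\ref{lin},
\begin{equation}\label{triv}
|U|\le1,\qquad|\nabla U|\le C(n)/z .
\end{equation}
Splitting $u=\zeta u+(1-\zeta)u$ with a cutoff $\zeta$ and using the same lemma gives $\mu(K)\le C_K\,\alpha(1+\mathcal E_s(u,\Omega))$ for compact $K\subset\Omega\times[0,\infty)$. So the first hypothesis of Theorem~\ref{t2} implies the second.

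We use the following facts from \cite{MPS,MSW} about a stationary $s$-harmonic map in $\Omega$. For $\zeta\in C^1_c(\Omega\times[0,\infty))$,
\begin{equation}\label{cons}
\int\nabla\zeta\cdot(U\wedge\nabla U)\,d\sigma=0 .
\end{equation}
For smooth fields $\XX$ with compact support in $\Omega\times[0,\infty)$ and $\XX^z=0$ on $\{z=0\}$,
\begin{equation}\label{stat}
\int\Big[e\Big(\div\XX+(\alpha-1)\frac{\XX^z}z\Big)-\sum_{i,k}\partial_iU\cdot\partial_kU\,\partial_i\XX^k\Big]d\sigma=0 .
\end{equation}
Consequently $\Theta(x,r)$ is nondecreasing in $r$. At points outside $\Sigma$,
\begin{equation}\label{point}
\mathrm{p.v.}\int\frac{u(x)\wedge u(y)}{|x-y|^{n+2s}}\,dy=0 .
\end{equation}
Finally, by \cite[Theorem 5.1 and Section 7]{MPS}, at each $x\in\Sigma$ the maps $u(x+r\,\cdot)$ subconverge strongly as $r\to0$ to a \emph{tangent map}. This map is nonconstant, $0$-homogeneous, stationary $s$-harmonic in every ball, and has $\Theta(0,\cdot)\equiv\Theta(x,0^+)$. A tangent map of a homogeneous map at $x\ne0$ is invariant in the direction $x$.

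We often drop the index $j$ from $\alpha_j$, $\sigma_j$, $U_j$ and $e_j$.

\section{Regularity below the vortex energy}

In this section $A\lesssim B$ means $A\le CB$ with $C$ depending only on $n$ and $\Lambda$.

\subsection{The vertical energy and the current}

A bound on $\Theta$ allows energy of order $1/\alpha$. The vertical part of the energy is much smaller.

\begin{lemma}\label{vert}
If $u$ is stationary $s$-harmonic in $B_{4r}$ and $\Theta(0,4r)\le\Lambda$, then
\[
\int_{B_r\times(0,r)}|\partial_zU|^2d\sigma\lesssim r^{n-2+\alpha}.
\]
\end{lemma}

\begin{proof}
We may take $r=1$. Let $\zeta$ be a product cutoff, equal to $1$ on $B_1\times[0,1]$ and supported in $B_2\times[0,2)$. Testing \eqref{stat} with $\XX=\zeta^2z\,\ee_z$ gives
\[
\int\zeta^2|\partial_zU|^2d\sigma=\alpha\int\zeta^2e\,d\sigma+\int z\,\partial_z(\zeta^2)\,e\,d\sigma-2\int\zeta\,\partial_zU\cdot(z\nabla\zeta\cdot\nabla U)\,d\sigma .
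\]
The first term is bounded by hypothesis. The second is bounded by \eqref{triv}, since $\partial_z\zeta=0$ for $z\le1$. In the third, $z|\nabla U|\lesssim1$, so Young's inequality concludes.
\end{proof}

Fix a smooth function $\psi$ with $\psi=1$ on $[0,1]$ and $\psi=0$ on $[2,\infty)$. Fix also a radial mollifier $\varphi\in C_c^\infty(B_{1/2})$, and write $\varphi_r=r^{-n}\varphi(\cdot/r)$.

\begin{lemma}[Averages of the current]\label{cur}
Let $u$ be stationary $s$-harmonic in $B_{4R}$ with $\Theta(0,4R)\le\Lambda$, and let
\[
J(x)\coloneqq\int\psi(z/R)\,U\wedge\nabla_xU\,d\lambda .
\]
Then $|\varphi_r*J(0)|\lesssim r^{\alpha-1}+\alpha^{-1/2}R^{\alpha-1}$ for all $r\in(0,R]$.
\end{lemma}

\begin{proof}
Let $t\le R$. We have $1-|U|\le|U-u|$, and Hardy's inequality gives
\[
\int_0^t|U-u|^2z^{-2}d\lambda\le\frac4{(2-\alpha)^2}\int_0^t|\partial_zU|^2d\lambda .
\]
Also $\int_t^\infty z^{-k}d\lambda\lesssim\alpha t^{\alpha-k}$ for $k=1,2$. Lemma~\ref{vert} and the Cauchy--Schwarz inequality therefore yield
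\begin{equation}\label{hardy}
\int_{B_t\times(0,\infty)}\Big(\frac{1-|U|}z\Big)^kd\sigma\lesssim t^{n-k+\alpha},\qquad k=1,2 .
\end{equation}

Choose $f\in C^\infty([0,1])$ with $f(\tau)=1/\tau$ for $\tau\ge\frac14$. Define $\tilde J$ like $J$, with the extra factor $f(|U|^2)$. The form $f(|w|^2)\,w\wedge dw$ is closed where $|w|\ge\frac12$. Hence, by \eqref{triv}, the differential of its pull-back by $U(\cdot,z)$ is bounded by $C(1-|U|)^2z^{-2}$. Moreover $|f(|U|^2)-1|\lesssim1-|U|$. Thus \eqref{hardy} gives
\[
\int_{B_t}|d\tilde J|\lesssim t^{n-2+\alpha},\qquad\int_{B_t}|\tilde J-J|\lesssim t^{n-1+\alpha}.
\]
By \eqref{cons} and \eqref{triv},
\[
|\div J|=\Big|\int R^{-1}\psi'(z/R)\,U\wedge\partial_zU\,d\lambda\Big|\lesssim R^{\alpha-2}\le t^{\alpha-2}.
\]

By Newton's theorem, $\varphi_{1/2}-\varphi=\Delta\Psi$ for some $\Psi\in C_c^\infty(B_1)$, so $\varphi_{t/2}-\varphi_t=t^2\Delta\Psi_t$. Since $\Delta\tilde J_k=\partial_k\div\tilde J+\sum_i\partial_i(\partial_i\tilde J_k-\partial_k\tilde J_i)$, we obtain
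\[
|(\varphi_{t/2}-\varphi_t)*J(0)|\lesssim t^{1-n}\int_{B_t}\big(|\div J|+|d\tilde J|\big)+t^{-n}\int_{B_t}|\tilde J-J|\lesssim t^{\alpha-1}.
\]
Sum over $t=2r,4r,\dots$ until $t\in(R/2,R]$. At that scale the Cauchy--Schwarz inequality and the energy bound give $|\varphi_t*J(0)|\lesssim\alpha^{-1/2}R^{\alpha-1}$.
\end{proof}

\subsection{Limits of smooth solutions}

\begin{lemma}\label{smooth}
Let $s_j\to1$ and $1\le M_j\le\alpha_j^{-1/2}$, and let $O\subset\R^n$ be open. Suppose that on each compact $K\subset O$, for large $j$, the map $u_j\colon\R^n\to\Sp^1$ is a smooth solution of \eqref{point} with $|\nabla u_j|\le C_KM_j$. Then, along a subsequence, $M_j^{-1}u_j\wedge\nabla u_j$ converges locally uniformly in $O$ to a closed and coclosed form $h$. Moreover, as measures in $O\times[0,\infty)$ and with the convention $h_z=0$,
\[
M_j^{-1}(U_j\wedge\nabla U_j)\,\sigma_j\rightharpoonup h\,dx,\qquad M_j^{-2}(\partial_iU_j\cdot\partial_kU_j)\,\sigma_j\rightharpoonup h_ih_k\,dx .
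\]
\end{lemma}

\begin{proof}
Fix a ball $B_{3\rho}\Subset O$, on which constants may depend, and write $M=M_j$. In this ball $u=\exp(i\phi)$ with $|\phi|+|\nabla\phi|\le CM$. Extend $\phi$ by zero. Using \eqref{point} and $|t-\sin t|\le2\min(|t|^3,|t|)$, we find in $B_{2\rho}$
\[
|(-\Delta)^s\phi|\le C\alpha\int_0^\infty\frac{\min(M^3t^3,Mt)}{t^{1+2s}}\,dt+C\alpha M\le C\alpha M^2=o(M).
\]
By Lemma~\ref{lin}, $\phi/M$ is bounded in $C^{1,1/4}(B_\rho)$. Its limits are harmonic, which proves the first claim.

It follows that $\|u\|_{C^{1,1/4}(B_\rho)}\le CM^2$. On $B_{\rho/2}\times(0,\infty)$, Lemma~\ref{lin} then gives
\[
|\nabla U|\le CM,\qquad|U-u|\le CMz,\qquad|\nabla U-(\nabla u,0)|\le CM^2z^{1/4}.
\]
For $z\le\alpha^4$ the last two errors are $o(1)$ and $o(M)$. Since $\lambda((0,\alpha^4))\to1$ and $\lambda((\alpha^4,Z))\to0$ for each $Z$, the second claim follows.
\end{proof}

\subsection{Schoen's argument and the sharp threshold}

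\begin{lemma}\label{schoen}
There is $s_0=s_0(n,\Lambda)<1$ such that the following holds for $s\in(s_0,1)$. Let $u$ be stationary $s$-harmonic in $B_{8R}$ with $\Theta(0,8R)\le\Lambda$. If $u$ is smooth in $B_\rho$ and $\rho\le\sqrt\alpha R$, then $|\nabla u(0)|\lesssim1/\rho$.
\end{lemma}

\begin{proof}
Otherwise there are examples with $s_j\to1$ and $\rho_j|\nabla u_j(0)|\to\infty$. Let $x_j$ maximise $(\rho_j/2-|x|)|\nabla u_j(x)|$ over $\overline B_{\rho_j/2}$, and let $S_j\to\infty$ be the maximum. Put $m_j=|\nabla u_j(x_j)|$ and $v_j=u_j(x_j+\cdot/m_j)$. Then
\[
|\nabla v_j(0)|=1,\qquad|\nabla v_j|\le2\ \text{ in }B_{S_j/2}.
\]
By Lemma~\ref{smooth} with $M_j=1$, the forms $v_j\wedge\nabla v_j$ subconverge to a bounded harmonic form $h$ on $\R^n$. Thus $h$ is constant and $|h|=1$.

Let $R_j'=m_jR_j\ge S_j/\sqrt\alpha$. For $v_j$ we have $\Theta(0,4R'_j)\le2^n\Lambda$, so Lemma~\ref{cur} applies with radius $R_j'$. By \eqref{triv}, the region $z>1$ contributes $O(\alpha)$ to the current $J_j$. Hence Lemma~\ref{smooth} gives $\varphi_r*J_j(0)\to h$ for each fixed $r$. On the other hand
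\[
\alpha^{-1/2}(R_j')^{\alpha-1}\le\alpha^{-\alpha/2}S_j^{\alpha-1}\to0 .
\]
Lemma~\ref{cur} now yields $1\lesssim1/r$ for every $r>0$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
Apply Lemma~\ref{schoen} at points $x\in B_{3/2}$ with $R=\frac1{16}$. This gives $|\nabla u(x)|\lesssim\dist(x,\Sigma)^{-1}+\alpha^{-1/2}$. Together with Lemma~\ref{lin} and \eqref{triv}, it proves \eqref{grad}.

Suppose that \eqref{lower} fails along a sequence $s_j\to1$. By monotonicity there are singular points with $\Theta(x,0^+)\le1-\eta$. Take a tangent map at such a point. If it is singular somewhere outside its subspace of translation invariance, replace it by a tangent map there. This enlarges the subspace and does not increase $\Theta$. After finitely many steps and a rotation, we reach a nonconstant $0$-homogeneous stationary map $w_j$ with $\Theta(0,\cdot)\le1-\eta$. It depends only on $x'\in\R^k$ and is smooth for $x'\ne0$. A jump across a hyperplane has infinite energy, so $k\ge2$. We may assume that $k$ does not depend on $j$.

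Lemma~\ref{schoen} with $R$ large gives $|\nabla w_j|\le C(n)/|x'|$. By Lemma~\ref{smooth}, $w_j$ subconverges in $C^1_{\rm loc}(\{x'\ne0\})$ to a homogeneous harmonic map $w$ into $\Sp^1$. Its restriction to $\Sp^{k-1}$ is harmonic. So either $w$ is constant, or $k=2$ and $w=\exp(i\kappa\vartheta+ic)$, where $\vartheta$ is the polar angle and $\kappa\in\mathbf Z\setminus\{0\}$.

If $w$ is constant, then for large $j$ we can write $w_j=\exp(i\phi_j)$, with $\phi_j$ homogeneous and of oscillation less than $1$. At a maximum point of $\phi_j$ the integrand in \eqref{point} has a sign. Hence $\phi_j$ is constant, a contradiction.

In the other case the extension of $w_j$ is a $0$-homogeneous function of $Y=(x',z)$. By Lemma~\ref{smooth},
\[
I_j\coloneqq\int_{1/2<|Y|<1}e\,dx'd\lambda\quad\text{satisfies}\quad\liminf I_j\ge\pi\kappa^2\log2 .
\]
By homogeneity, $\int_{|Y|<\delta}e\,dx'd\lambda=\delta^\alpha I_j/(1-2^{-\alpha})$. Since $B_1^+$ contains $\{|Y|<\delta\}\times B^{n-2}_{1-\delta}$, we get $\liminf\Theta(0,1)\ge(1-\delta)^{n-2}\kappa^2$ for every $\delta\in(0,1)$. This contradicts $\Theta(0,1)\le1-\eta$.
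\end{proof}

\section{Convergence to a stationary varifold}

\begin{proof}[Proof of Theorem~\ref{t2}]
Along a subsequence, $\mu_j\rightharpoonup\mu$, and $\Sigma(u_j)$ converges locally to a relatively closed set $\Sigma_\infty\subset\Omega$. By \eqref{triv}, $\mu$ is carried by $\{z=0\}$. Monotonicity passes to the limit, so
\[
\theta(x)\coloneqq\lim_{r\to0}\frac{\mu(B_r(x))}{\omega_{n-2}r^{n-2}}
\]
exists and is finite everywhere. By \eqref{lower}, $\theta\ge1$ on $\Sigma_\infty$. Hence $\Sigma_\infty$ has locally finite $\Ha^{n-2}$ measure.

In $\Omega\setminus\Sigma_\infty$, estimate \eqref{grad} allows us to apply Lemma~\ref{smooth} with $M_j=\alpha_j^{-1/2}$. We obtain a closed and coclosed form $h$ there, with $\mu=\frac1{2\pi}|h|^2dx$. In particular $h\in L^2_{\rm loc}(\Omega)$. The set $\Sigma_\infty$ has zero $2$-capacity, so there are cutoffs that vanish near it and tend to $1$ in $H^1_{\rm loc}$. Inserting them in the weak formulation shows that $dh=0$ and $\div h=0$ in all of $\Omega$. Thus $h$ is smooth, and $\frac12|h|^2I-h\otimes h$ is divergence free.

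We may also assume that, for $1\le i,k\le n$,
\begin{equation}\label{stress}
\frac\alpha\pi\,(\partial_iU_j\cdot\partial_kU_j)\,\sigma_j\rightharpoonup S_{ik}\,\mu ,
\end{equation}
with $S$ symmetric and nonnegative. By Lemma~\ref{vert}, $\alpha|\partial_zU_j|^2\sigma_j\rightharpoonup0$, so $\operatorname{tr}S=2$. Testing \eqref{stat} with $\XX=\psi(z)(\xi(x),0)$ and using \eqref{triv} where $\psi'\neq0$, we find that $(I-S)\mu$ is divergence free. Outside $\Sigma_\infty$ this measure equals $\frac1\pi(\frac12|h|^2I-h\otimes h)\,dx$. Therefore $(I-S)\nu$ is divergence free, where $\nu$ is the restriction of $\mu$ to $\Sigma_\infty$.

We conclude as in \cite{Lin}. The measure $\nu$ has positive and finite density on its support $\Sigma_\infty$, so it is $(n-2)$-rectifiable by Preiss's theorem \cite{Preiss}. Blow up at a Lebesgue point $x$ of $S$ at which $\nu$ has a tangent plane $\Pi$. The constant matrix $I-S(x)$ times area measure on $\Pi$ is divergence free, so $S(x)$ is the identity on $\Pi^\perp$. As $S(x)\ge0$ has trace $2$, it is the orthogonal projection onto $\Pi^\perp$. Hence the rectifiable varifold $V$ with weight $\nu$ is stationary.
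\end{proof}

\section{Integrality in dimension three}

From now on $n=3$. Let $\Phi_t$ be a smooth family of diffeomorphisms of the closed half-space, with $\Phi_0=\mathrm{id}$ and $\Phi_t=\mathrm{id}$ outside a compact subset of $\Omega\times[0,\infty)$. The energy of $U\circ\Phi_t^{-1}$ over the image of a region is the integral over that region of
\begin{equation}\label{pull}
\tfrac12|\nabla U\,(D\Phi_t)^{-1}|^2\det D\Phi_t\,(\Phi_t^z/z)^{\alpha-1}\,d\sigma .
\end{equation}
By \eqref{stat}, the second derivative of the energy at $t=0$ is a quadratic form $Q$ in $\XX=\partial_t\Phi_t|_{t=0}$. We call $u$ \emph{stable} in a half-ball if $Q\ge0$ on fields supported in it, the flat boundary included.

If $\tilde U-U$ has compact support in $\Omega\times[0,\infty)$ and $\tilde u$ is the trace of $\tilde U$, then
\[
\mathcal E_s(\tilde u,\Omega)-\mathcal E_s(u,\Omega)\le\frac{\delta_s}{2\alpha}\int\big(|\nabla\tilde U|^2-|\nabla U|^2\big)d\sigma .
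\]
Indeed, the terms linear in $\tilde U-U$ agree, and the quadratic ones are ordered by minimality of the extension. So the second variation of $\mathcal E_s$ along the trace of $\XX$ is at most $\frac{\delta_s}\alpha Q(\XX)$. Since $Q$ is local, a map of index at most $N$ is stable in at least one of any $N+1$ disjoint half-balls.

Write $X=(y,Y)$, with $y=x_1$, $x'=(x_2,x_3)$ and $Y=(x',z)$. Let $L=\{Y=0\}$ and
\[
P\coloneqq\partial_yU,\qquad D\coloneqq Y\cdot\nabla_YU,\qquad\langle g\rangle(y)\coloneqq\int g(y,Y)\,dx'd\lambda .
\]
We call a sequence $(u_j)$ \emph{admissible with density} $\theta>0$ if
\begin{itemize}
\item $s_j\to1$;
\item $u_j$ is stationary $s_j$-harmonic and stable in half-balls $B^+_{R_j}$ with $R_j\to\infty$;
\item $\mu_j\rightharpoonup\theta\,\Ha^1|_L$.
\end{itemize}
Let $\mathcal A$ be the set of all such densities. By Theorem~\ref{t2}, $\mathcal A\subset[1,\infty)$. Call $\theta\in\mathcal A$ \emph{indecomposable} if it is not a sum of two or more elements of $\mathcal A$. Every element of $\mathcal A$ is then a finite sum of indecomposable ones.

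Below, $C$ depends only on $\theta$, and $o(\cdot)$ refers to $j\to\infty$ with all other parameters fixed. For an admissible sequence, Theorem~\ref{t2} and \eqref{stress} give $\Sigma_j\coloneqq\Sigma(u_j)\to L$ and $\alpha|P|^2\sigma\rightharpoonup0$. Theorem~\ref{t1}, applied in large balls, gives on compact sets
\begin{equation}\label{grad2}
|\nabla U_j|\le C/\dist(\cdot,\Sigma_j)+o(\alpha^{-1/2}).
\end{equation}
An admissible sequence is \emph{clean} if, on each compact set and for large $j$, \eqref{grad2} holds without the last term.

Fix a smooth nonincreasing radial cutoff $\chi(Y)$, equal to $1$ for $|Y|\le\frac12$ and to $0$ for $|Y|\ge1$. Let $g(y,Y)$ be smooth and vanish for $|Y|\ge1$, and set $F_g\coloneqq\langle g\,(e-|P|^2)\rangle$. Testing \eqref{stat} with $\zeta(y)g\,\ee_1$, with $\zeta(y)\chi\,\ee_k$ for $k=2,3$, and with $\zeta(y)\chi\,(0,Y)$ gives, respectively,
\begin{gather}
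F_g'=F_{\partial_yg}-\langle P\cdot(\nabla_Yg\cdot\nabla_YU)\rangle,\label{I1}\\
\big|\langle\chi\,P\cdot\partial_kU\rangle'\big|\le C\langle|\nabla\chi|\,e\rangle,\label{I2}\\
\int\zeta\chi\,(\alpha e+|P|^2)\,d\sigma=\int\zeta'\chi\,P\cdot D\,d\sigma+\int\zeta\,\big[D\cdot(\nabla\chi\cdot\nabla U)-(Y\cdot\nabla\chi)\,e\big]d\sigma .\label{I3}
\end{gather}
Note that $\big|e-|P|^2\big|\le e$.

\subsection{Good slices}

Let $Z(y_0,r)$ be the set of points of $\Sigma_j$ with $|y-y_0|\le r$ and $|Y|\le2$.

\begin{lemma}\label{slices}
Let $(u_j)$ be admissible with indecomposable density $\theta$. There are sets $G_j\subset(-2,2)$ with $|(-2,2)\setminus G_j|\to0$ and the following properties.
\begin{itemize}
\item[(i)] $\frac1{2r}\int_{\{|y-y_0|<r\}}\chi\,d\mu_j\to\theta$, uniformly in $y_0\in G_j$ and $r\in(0,2]$.
\item[(ii)] For large $j$, all $y_0\in G_j$ and all $r\in[\alpha^3,1]$, the set $Z(y_0,r)$ is nonempty and its projection to the $Y$ variable has diameter at most $r$.
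\item[(iii)] If $y_j\in G_j$, $x_j\in Z(y_j,\alpha^3)$ and $r_j\in[\alpha^3,\alpha]$, then $u_j(x_j+r_j\,\cdot)$ is a clean admissible sequence with density $\theta$.
\end{itemize}
\end{lemma}

\begin{proof}
The functions $p_j=\alpha\langle\mathbf 1_{\{|Y|\le1\}}|P|^2\rangle$ tend to $0$ in $L^1(-4,4)$. Let $G_j$ be the set of points of $(-2,2)$ where the maximal function of $p_j\mathbf 1_{(-4,4)}$ is at most $\|p_j\|_{L^1}^{1/2}$. The weak $(1,1)$ inequality gives $|(-2,2)\setminus G_j|\to0$. By \eqref{I1}, $\alpha F_\chi'\to0$ in $L^1(-4,4)$. Since $\frac\alpha\pi F_\chi\rightharpoonup\theta$, this convergence is uniform, and (i) follows.

Now fix $y_j\in G_j$ and $r=r_j\in[\alpha^3,1]$ with $r_j\to0$. Note that $r^\alpha\to1$. Let $T=\{|y-y_j|<r,\ |Y|\le1\}$.

\emph{Step 1: the energy in $T$ lies near $\Sigma_j$.}
Let $\rho\in[r,\frac14]$. By \eqref{lower}, the half-ball of radius $\rho/2$ about a point of $Z(y_j,\rho)$ has mass at least $\rho/2$. By (i), $Z(y_j,\rho)$ is therefore covered by at most $C$ balls of radius $\rho$.

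It follows that, for $\rho\ge r$, the points of $T$ whose distance from $\Sigma_j$ lies in $[\rho,2\rho]$ form a set of $\sigma$-measure at most $Cr\rho^2$. (For $\rho>\frac1{12}$ this is trivial.) Using \eqref{grad2} and summing over dyadic $\rho$, we get
\begin{equation}\label{diffuse}
\mu_j\big(T\cap\{\dist(\cdot,\Sigma_j)\ge r\}\big)\le Cr\alpha\log(1/r)+o(r)=o(r).
\end{equation}

\emph{Step 2: blow-up.}
Pass to a subsequence and group the balls that cover $Z(y_j,2r)$. We find a number $K$ and finitely many points $x^i_j\in\{y=y_j,\ z=0\}$, at mutual distances $\gg r$, such that the balls $B_{Kr}(x_j^i)$ cover $Z(y_j,2r)$ and each meets it.

Apply Theorem~\ref{t2} to $u_j(x_j^i+r\,\cdot)$. By monotonicity the limit measure $\mu^i$ satisfies $\mu^i(B_R)\le CR$ for all $R$, so its harmonic form vanishes. Since $y_j\in G_j$, the matrix $S$ in \eqref{stress} has $S_{11}=0$, and so $S\ee_1=0$. As $(I-S)\mu^i$ is divergence free, $\mu^i$ is invariant under translations in $y$. Its density is at least $1$ on its support. Hence $\mu^i$ is a finite sum of lines parallel to $L$, with constant densities.

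These lines are the limit of the rescaled singular sets, so they lie in $\{|Y|\le K\}$. A further slow blow-up shows that each of their densities belongs to $\mathcal A$. By (i) and \eqref{diffuse}, the densities of all the lines, for all $i$, add up to $\theta$. Since $\theta$ is indecomposable, there is exactly one point $x^i_j$ and one line, and its density is $\theta$.

\emph{Step 3: conclusion.}
By Step 2 and the Hausdorff convergence of singular sets, $Z(y_j,r_j)$ is nonempty and its projection has diameter $o(r_j)$. If $r_j$ stays away from $0$, the same is true because $\Sigma_j\to L$. As the sequences $y_j$ and $r_j$ were arbitrary, (ii) follows.

In (iii), every subsequential limit is a line of density $\theta$ parallel to $L$, and it contains the origin. After rescaling by $r_j\le\alpha$ the last term in \eqref{grad2} tends to $0$, while the distance to the singular set stays bounded on compact sets. So the sequence is clean.
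\end{proof}

\subsection{The height estimate}

Define the scale invariant excess
\[
E_j(x,r)\coloneqq1+\min_{v\in\Sp^2}\ r^{-1-\alpha}\int_{B_r^+(x)}|\partial_vU_j|^2d\sigma .
\]

\begin{lemma}\label{height}
Let $(u_j)$ be a clean admissible sequence with indecomposable density, and let $E_j=E_j(0,8)$. After composing $u_j$ with rigid motions of $\R^3$ that tend to the identity, we have for every $\delta\in(0,1]$
\begin{equation}\label{H}
\int_{\{|y|<3/2,\ |Y|<\delta/4\}}|Y|^2e\,d\sigma\le C\delta^2+o(E_j),\qquad\int_{\{|y|<1\}}\chi|P|^2d\sigma\le C+o(E_j).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{stress}, $\alpha E_j\to0$ and the optimal directions $v$ tend to $\pm\ee_1$. After a rotation we may assume that $\ee_1$ is optimal.

\emph{Step 1: the centre of mass is straight.}
Since the sequence is clean, $|\nabla U|\le C$ on $\spt\nabla\chi\cap\{|y|\le4\}$. By \eqref{I1} and \eqref{I2}, on $(-4,4)$ we have, for $k=2,3$,
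\[
F_\chi'=O(1),\qquad F'_{\chi x_k}=-\langle\chi P\cdot\partial_kU\rangle+O(1),\qquad\langle\chi P\cdot\partial_kU\rangle'=O(1).
\]
Hence there are a constant $A=(\pi\theta+o(1))/\alpha$ and an affine map $c=c_j\colon\R\to\R^2$ such that
\begin{equation}\label{com}
F_\chi=A+O(1),\qquad F_{\chi x'}=A\,c(y)+O(1).
\end{equation}
The Cauchy--Schwarz inequality gives $A|c'|\le C\sqrt{E_j/\alpha}$, that is $|c'|^2\le C\alpha E_j$. Also $c\to0$ uniformly on $(-4,4)$, because $\mu_j$ concentrates on $L$. We regard $c(y)$ as a value of $Y$ with $z=0$. Put
\[
\chi_\delta=\chi(\cdot/\delta),\qquad g=\chi_\delta\,|Y-c(y)|^2,\qquad N=\langle g\,e\rangle .
\]

\emph{Step 2: good slices.}
Let $y_0\in G_j$ and $T=\{|y-y_0|<\alpha\}$. Let $b$ be the $Y$ coordinate of a point of $Z(y_0,\alpha^3)$, so that $b=o(1)$. By Lemma~\ref{slices}(ii), every singular point with $|y-y_0|\le1$ and $|Y|\le2$ has $|Y-b|\le\max(|y-y_0|,\alpha^3)$. Hence
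\[
\dist(X,\Sigma_j)\ge\tfrac14|Y-b|\qquad\text{if }X\in T,\ |Y|\le1,\ |Y-b|\ge4\alpha ,
\]
and at such points $e\le C|Y-b|^{-2}$. By Lemma~\ref{slices}(i), $\int_T\chi e\,d\sigma\le C$. Therefore
\begin{equation}\label{mom}
\frac1\alpha\int_T\chi_\delta\,|Y-b|^k\,e\,d\sigma\le C\alpha^{k-1}+C\delta^k,\qquad k=1,2 .
\end{equation}
Taking $k=\delta=1$ and comparing with \eqref{com} gives $A|c(y_0)-b|\le C$. So $|c(y)-b|\le C\alpha$ on $T$. Then \eqref{mom} with $k=2$ shows that the average of $N$ over $(y_0-\alpha,y_0+\alpha)$ is at most $C\delta^2+C\alpha$.

\emph{Step 3: all slices.}
Partition $(-2,2)$ into intervals of length $\tau_j\to0$, each of which contains such an interval $(y_0-\alpha,y_0+\alpha)$. Since $F_g\le N$, each contains a point where $F_g\le C\delta^2+C\alpha$. Therefore
\[
\int_{-2}^2F_g\le C\delta^2+C\alpha+\tau_j\int_{-2}^2|F_g'| .
\]
By \eqref{I1} and Young's inequality,
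\[
|F_g'|\le C\big(N+|c'|^2\langle\chi e\rangle+\langle\chi|P|^2\rangle\big)+C_\delta,\qquad\text{so}\qquad\int_{-2}^2|F'_g|\le C\int_{-2}^2N+C_\delta E_j .
\]
Next, $N=F_g+\langle g|P|^2\rangle$. Fix $\delta'\in(0,\delta)$. For large $j$ we have $g\le4\delta'^2$ where $|Y|<\delta'$, and $g|P|^2\le C$ where $\delta'\le|Y|\le\delta$. As $\delta'$ is arbitrary, $\int_{-2}^2\langle g|P|^2\rangle\le C\delta^2+o(E_j)$. Absorbing the term $C\tau_j\int N$, we conclude that
\[
\int_{-2}^2N\le C\delta^2+o(E_j).
\]

Now move the graph of $c$ onto $L$ by a rigid motion. This gives the first estimate in \eqref{H}. In the new coordinates $|D|^2\le2|Y|^2e$, so $\int_{\{|y|<3/2\}}\chi|D|^2d\sigma\le C+o(E_j)$. The second estimate follows from \eqref{I3} and Young's inequality, with $\zeta$ the square of a cutoff between $[-1,1]$ and $(-\frac32,\frac32)$.
\end{proof}

\subsection{The second variation}

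\begin{lemma}\label{square}
Every indecomposable $\theta\in\mathcal A$ is the square of an integer.
\end{lemma}

\begin{proof}
\emph{Step 1: bounded excess.}
Take an admissible sequence with density $\theta$, and points $x_j$ as in Lemma~\ref{slices}(iii). For any $r_j\in[\alpha^3,\alpha]$, Lemma~\ref{height} applies to $u_j(x_j+r_j\,\cdot)$. It gives $E_j(x_j,r_j/4)\le C+o(E_j(x_j,8r_j))$. As $r_j$ is arbitrary, for large $j$
\[
E_j(x_j,r/32)\le C+\tfrac1{32}E_j(x_j,r)\qquad\text{for all }r\in[8\alpha^3,\alpha].
\]
Since $E_j(x_j,\alpha)\le C/\alpha$, iteration gives a radius comparable to $\alpha^2$ at which the excess is at most $C$. Rescale at that radius and apply Lemma~\ref{height} once more. We obtain a clean admissible sequence with density $\theta$, still called $u_j$, for which \eqref{H} holds with $E_j\le C$.

\emph{Step 2: the limit away from the axis.}
By Lemma~\ref{smooth} with $M_j=1$, along a subsequence $u_j\wedge\nabla u_j\to h$ in $\R^3\setminus L$, with $|h|\le C/|x'|$. The circulation of $h$ around $L$ is $2\pi\kappa$ for some $\kappa\in\mathbf Z$. Thus $h=\kappa\nabla\vartheta+\nabla f$, where $\vartheta$ is the polar angle of $x'$. The function $f$ is harmonic outside $L$ and $|\nabla f|\le C/|x'|$, so $f\in W^{1,1}_{\rm loc}(\R^3)$.

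By \eqref{lower}, the $\rho$-neighbourhood of $\Sigma_j$ has volume $O(\rho^{2-\alpha})$ in each compact subset of $\R^3$. So $1/\dist(x,\Sigma_j)$ is bounded in $L^{3/2}_{\rm loc}(\R^3)$. As the sequence is clean, $(U_j\wedge\nabla U_j)\sigma_j\rightharpoonup h\,dx$ also across $L$. By \eqref{cons}, $\div h=0$ in $\R^3$, and hence $f$ is harmonic in $\R^3$. The average of $|\nabla f|$ over $B_R$ is $O(1/R)$, so $\nabla f=0$.

Therefore, in $\{Y\ne0\}$,
\begin{equation}\label{outer}
(\partial_iU_j\cdot\partial_kU_j)\,\sigma_j\rightharpoonup\kappa^2\,\partial_i\vartheta\,\partial_k\vartheta\,dx .
\end{equation}
In particular $|P|^2\sigma$ and $|D|^2\sigma$ tend to $0$ there. Letting $\delta\to0$ in \eqref{H} gives
\[
\int_{\{|y|<1\}}\chi|D|^2d\sigma\to0,\qquad\int_{\{|y|<1\}}\chi|P|^2d\sigma\le C .
\]
We can now pass to the limit in \eqref{I3} for $\zeta\in C_c^\infty(-1,1)$. The right-hand side tends to $\pi\kappa^2\int\zeta$, and $\alpha e\,\sigma\rightharpoonup\pi\theta\,\Ha^1|_L$. Hence, in $\{|y|<1\}$,
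\begin{equation}\label{p}
|P|^2\sigma\rightharpoonup p\,\Ha^1|_L,\qquad p\coloneqq\pi(\kappa^2-\theta)\ge0 .
\end{equation}

\emph{Step 3: stability.}
Fix a nonzero $\xi\in C_c^\infty(-1,1)$ and let
\[
\Phi_t(y,Y)\coloneqq\big(y+t\,\xi(y)\chi(Y),\ \exp\!\big(t\,\xi'(y)\chi(Y)\big)\,Y\big).
\]
We compute the limit of the coefficient of $t^2$ in the integral of \eqref{pull}.

Where $|Y|<\frac12$, the density in \eqref{pull} equals
\[
\frac12(1+t\xi')\exp(\alpha t\xi')\,|\nabla_YU|^2+\frac12\,\frac{\exp((2+\alpha)t\xi')}{1+t\xi'}\,|P-t\xi''D|^2 .
\]
Its coefficient of $t^2$ is
\[
\frac12\Big(\alpha+\frac{\alpha^2}2\Big)\xi'^2|\nabla_YU|^2+\frac12\big(1+O(\alpha)\big)\xi'^2|P|^2+O\big(|P||D|+|D|^2\big).
\]
By Step 2, the integral of this expression tends to $(\pi\theta+\frac p2)\int\xi'^2dy$.

Where $|Y|\ge\frac12$, the coefficient is a quadratic form in $\nabla U$ with continuous, compactly supported coefficients. Let $\phi_t$ be the restriction of $\Phi_t$ to $\{z=0\}$. On $\{z=0\}$ the matrix $D\Phi_t$ is block diagonal, and for $\alpha=0$ the Jacobian factor in \eqref{pull} reduces to $\det D\phi_t$. By \eqref{outer}, the limit is therefore the coefficient of $t^2$ in the Dirichlet energy of $\exp(i\kappa\vartheta)\circ\phi_t^{-1}$ over $\phi_t(\{|y|<1,\ \frac12<|x'|<1\})$. The map $\phi_t$ preserves $\vartheta$, and this image is
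\[
\big\{(y+t\xi(y),x'):\ |y|<1,\ \tfrac12\exp(t\xi'(y))<|x'|<1\big\}.
\]
So that energy equals
\[
\pi\kappa^2\int_{-1}^1(\log2-t\xi')(1+t\xi')\,dy ,
\]
and its coefficient of $t^2$ is $-\pi\kappa^2\int\xi'^2dy$.

Adding the two contributions and using stability and \eqref{p}, we get
\[
0\le\Big(\pi\theta+\frac p2-\pi\kappa^2\Big)\int\xi'^2dy=-\frac p2\int\xi'^2dy .
\]
Thus $p=0$, that is $\theta=\kappa^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}]
By Lemma~\ref{square}, $\mathcal A$ consists of integers. Let $N$ bound the indices. Call $x\in\Omega$ bad if, for every small $r$, the map $u_j$ is unstable in $B_r^+(x)$ for all large $j$. There are at most $N$ bad points.

At $\|V\|$-almost every other point $x$, the blow-ups of $\frac1{2\pi}|h|^2dx+\|V\|$ converge to a line with density $\theta(x)$. A subsequence of $(u_j)$ is stable in a fixed half-ball about $x$. If $r_j\to0$ slowly enough, then along this subsequence, and after a rotation, $u_j(x+r_j\,\cdot)$ is admissible with density $\theta(x)$. Hence $\theta(x)\in\mathcal A$ is an integer.
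\end{proof}

\appendix
\section{Uniform linear estimates}

\begin{lemma}\label{lin}
Let $s\in[\frac34,1)$, let $w$ be bounded on $\R^n$, and let $W$ be its extension. The following hold with $C=C(n)$.
\begin{itemize}
\item[(i)] $|\nabla W(x,z)|\le C\|w\|_\infty/z$.
\item[(ii)] If $|w(x+v)-w(x)|\le M|v|$ for all $v\in\R^n$, then $|\nabla W(x,z)|\le CM$.
\item[(iii)] If $|w(x+v)-w(x)-\nabla w(x)v|\le M|v|^{5/4}$ for all $v\in\R^n$, then
\[
|\nabla W(x,z)-(\nabla w(x),0)|\le CMz^{1/4}.
\]
\item[(iv)] If $w$ is smooth in $B_2$, $|w|\le M$ in $\R^n$, and $|\nabla w|+|(-\Delta)^sw|\le M$ in $B_2$, then $\|w\|_{C^{1,1/4}(B_1)}\le CM$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $|\nabla_{v,z}K_z(v)|\le Cz^{2s-1}(|v|+z)^{-n-2s}$. Since $2s\ge\frac32$, it follows that
\[
\int|v|^\gamma|\nabla_{v,z}K_z(v)|\,dv\le Cz^{\gamma-1}\qquad\text{for }\gamma\in\{0,1,\tfrac54\}.
\]
Affine functions are their own extensions, so (i)--(iii) follow.

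For (iv), take $\zeta\in C_c^\infty(B_{3/2})$ equal to $1$ on $B_1$. In $B_{7/4}$,
\[
(-\Delta)^s(\zeta w)=\zeta(-\Delta)^sw+w(-\Delta)^s\zeta-c_{n,s}\int\frac{(w(x)-w(y))(\zeta(x)-\zeta(y))}{|x-y|^{n+2s}}\,dy .
\]
This is bounded by $CM$, because $c_{n,s}\int\min(|v|^2,1)|v|^{-n-2s}dv\le C$. Outside $B_{7/4}$ the same bound is immediate.

The multiplier $|\xi|^{-2s}$, smoothly cut off to a fixed annulus, has a kernel bounded in $L^1$ uniformly in $s$. So the Littlewood--Paley piece of $\zeta w$ at frequency $2^k$, $k\ge0$, is bounded by $CM2^{-2sk}\le CM2^{-3k/2}$. Summing in $k$ gives the $C^{1,1/4}$ estimate.
\end{proof}

\end{document}
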